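\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\oP}{\overline{P}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Area}{{\rm Area}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Degenerations of constant scalar curvature metrics on toric surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

This paper is about what happens to K\"ahler metrics of constant scalar curvature on toric surfaces when stability is lost. Donaldson proved in \cite{D4} that these metrics exist in the K-stable case, and in Section 6.2 of that paper he conjectured how they behave at the boundary of the stable region. The polygon should break into pieces along certain lines, the metrics should collapse over these lines, and a generalised Taub--NUT metric should bubble off wherever one of the lines meets a vertex. We prove this conjecture. The main step is a pointwise curvature estimate which needs no hypothesis on stability, diameter or local volume.

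We first fix notation. Let $P\subset\bR^2$ be a bounded open convex polygon, with an affine defining function $\ell_E$, positive on $P$, for each edge $E$. These functions determine a boundary measure $\sigma$, equal on $E$ to arc length divided by the Euclidean norm of $d\ell_E$. Let $A$ be a smooth function. A {\it solution} for the data $(P,\sigma,A)$ is a function $u$ satisfying Abreu's equation \cite{Ab}
\begin{equation}\label{abreu} \sum_{i,j}\partial_i\partial_j u^{ij}=-A \end{equation}
and the Guillemin boundary conditions: $u-\sum \ell_E\log \ell_E$ is smooth on $\oP$, and $u$ has positive Hessian in $P$ and along the interior of each edge. We put
$$ g=\sum u_{ij}dx_idx_j,\qquad G=g+\sum u^{ij}d\theta_id\theta_j . $$
The K\"ahler metric $G$ has scalar curvature $A$. With suitable periods for the $\theta_i$ it extends smoothly over any given edge or vertex, so the norm $|\Rm|$ of its curvature is a function on $\oP$. For Delzant data these local pieces form a compact toric surface. Any solution satisfies
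\begin{equation}\label{parts} L(f):=\int_{\partial P}f\,d\sigma-\int_P Af\,dx=\int_P\sum u^{ij}f_{ij}\,dx \end{equation}
for smooth $f$. In particular, if $\lambda$ is an affine function with unit gradient which changes sign on $P$, and $\lambda^+=\max(\lambda,0)$, then
\begin{equation}\label{line} L(\lambda^+)=\int_{P\cap\{\lambda=0\}}|d\lambda|_g^2 , \end{equation}
the integral being taken with respect to Euclidean length.

Call a family of data {\it bounded} if the functions $A$ lie in a bounded subset of $C^\infty(\bR^2)$ and there is a $K$ such that:
\begin{itemize}
\item $P$ lies in $\{|x|\le K\}$ and contains a disc of radius $K^{-1}$;
\item the exterior angles of $P$ are at least $K^{-1}$, and $K^{-1}\le|d\ell_E|\le K$;
\item $A\ge K^{-1}$ on $P$.
\end{itemize}
The number of edges is then bounded, but edges may be arbitrarily short. For constant $A$ the conditions on $A$ follow from the others, since $L(1)=0$.

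\begin{thm}\label{T1}
For each bounded family there is a constant $C$ such that every solution with data in the family satisfies
$$ |\Rm|\le C\,(1+d^{-2}), $$
where $d$ is the Riemannian distance to the set of vertices.
\end{thm}

A constant scalar curvature K\"ahler metric is invariant under a maximal compact torus of automorphisms. So we have the following consequence.

\begin{cor}
Let $X$ be a compact toric surface, with Euler number $\chi$. Consider all constant scalar curvature K\"ahler metrics of unit volume on $X$ whose classes lie in a given bounded subset of $H^2(X,\bR)$. There is a $C$ such that each of them satisfies $|\Rm|\le C(1+d^{-2})$, where $d$ is the distance to a set of $\chi$ points.
\end{cor}

To describe the behaviour at these points we need the metrics of \cite[Section 6.1]{D4}. For $a_1,a_2\ge0$ let $T(a_1,a_2)$ be the toric metric on $\bR^4$ given over the quadrant $\{\eta_1,\eta_2\geq 0\}$ by
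\begin{equation}\label{TN} x_i=\eta_i+a_i\eta_1\eta_2,\qquad g=(1+a_2\eta_1+a_1\eta_2)\Big(\frac{d\eta_1^2}{\eta_1}+\frac{d\eta_2^2}{\eta_2}\Big). \end{equation}
It is complete and scalar-flat, and multiplying $(a_1,a_2)$ by a positive constant only rescales it. The metric $T(0,0)$ is flat and $T(1,1)$ is the Taub--NUT metric. If $a_1,a_2>0$ the volume growth is cubic, so the metric is not flat.

Now let $u_\alpha$ be solutions for data $(P_\alpha,\sigma_\alpha,A_\alpha)$ converging to $(P,\sigma,A)$. By this we mean that all the polygons have the same number of edges, the defining functions converge, and $A_\alpha\to A$ in $C^\infty$. A {\it crease} of the limit data is a chord $\oP\cap\{\lambda=0\}$, where $\lambda$ changes sign on $P$ and $L(\lambda^+)=0$. Let $Z$ be the union of the creases.

\begin{thm}\label{T2}
Suppose $A>0$ on $\oP$. Then the creases are pairwise disjoint, $Z$ is a proper closed subset of $\oP$, and for some $d_0>0$ the following hold.
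\begin{enumerate}
\item On each component $Q$ of $\oP\setminus Z$ the $u_\alpha$ converge, after subtracting affine functions, to a solution of (\ref{abreu}) with Guillemin boundary conditions along $Q\cap\partial P$. The limiting metric is complete, has bounded curvature, and depends only on $(P,\sigma,A)$. If there is exactly one crease $\{\lambda=0\}$, and the $u_\alpha$ are normalised to converge on $\{\lambda<0\}$, then $u_\alpha/n_\alpha\to\lambda^+$ locally uniformly in $P$ for some $n_\alpha\to\infty$.
\item The metrics collapse over $Z$. If $x_\alpha\to x\in Z$, then the volume lying over the $g_\alpha$-ball $B(x_\alpha,d_0)$ tends to zero, and the distance from $x_\alpha$ to any fixed point of $P\setminus Z$ tends to infinity.
\item Let $v_\alpha\to v$ be vertices, and let $M_\alpha$ be the maximum of $|\Rm|$ on $B(v_\alpha,d_0)$. If $v\notin Z$ then $M_\alpha$ is bounded. If $v\in Z$, write the crease through $v$ as $\ell_2=b\,\ell_1$, where $\ell_1,\ell_2$ define the edges at $v$. Then $M_\alpha\to\infty$, and the metrics $M_\alpha G_\alpha$, based at $v_\alpha$, converge to a constant multiple of $T(1,b)$.
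\end{enumerate}
In particular, the curvature stays bounded if and only if no crease passes through a vertex.
\end{thm}

In the first item convergence is in $C^\infty$ on compact subsets of the interior of $Q$. Over boundary points, and in the third item, we mean smooth pointed convergence of the four-dimensional metrics. No passage to subsequences is needed. The proof also gives an effective form of the existence theory.

\begin{cor}\label{C2}
In a bounded family whose edge lengths are bounded below, every solution satisfies $|\Rm|\le C/\mu$, where
$$ \mu=\inf_\lambda \frac{L(\lambda^+)}{\min\left(\int_{\partial P}\lambda^+d\sigma,\ \int_{\partial P}(-\lambda)^+d\sigma\right)} $$
and $\lambda$ runs over affine functions changing sign on $P$. The power of $\mu$ is optimal.
\end{cor}

We make two remarks about earlier work. First, the existence theorem of \cite{D4} was extended to extremal metrics by Chen, Li and Sheng \cite{CLS}, and existence under uniform stability is known in all dimensions through the work of Chen and Cheng \cite{CC} (see also \cite{LLS}). These estimates depend on a stability or coercivity constant, so they say nothing in the limit considered here. The case $Z=\emptyset$ of Theorem \ref{T2} is the closedness statement on which \cite{D4} rests, and our proof of it is independent. The decomposition of a semistable polygon along creases was proposed in \cite{D1} and constructed by Sz\'ekelyhidi \cite{Sz}. Explicit complete metrics on quadrilaterals are studied in \cite{AAS}.

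Second, the general compactness theorems for these metrics \cite{An1,TV,CW}, including the recent \cite{ZZ}, assume a Sobolev or non-collapsing bound. Theorems \ref{T1} and \ref{T2} are analogues of the results of Cheeger and Tian \cite{CT} on collapsing Einstein $4$-manifolds, and they fit the picture proposed by Anderson \cite{An2}.

The central idea is to use the conformal structure of $g$, and to regard both $x$ and $r=\det(u_{ij})^{-1/2}$ as unknown functions on a half-plane. When $A=0$ the function $r$ is harmonic. This is the basis of Joyce's construction \cite{J,D4} and of the work on scalar-flat instantons in \cite{AS,W}. When $A>0$ it is superharmonic, and we will see that this gives a uniform boundary theory for the linear equation satisfied by $x$. The argument runs as follows.
\begin{enumerate}
\item In Section 2 we prove interior estimates relative to the hyperbolic metric.
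\item Section 3 is the heart of the paper. We show that $\sigma$, which is the boundary flux of $r$, is a doubling measure, and deduce sharp estimates for $r$ and $x$ at the boundary.
\item In Section 4 we treat the edges and prove Theorem \ref{T1}. In Section 5 we identify the blow-up limits at the vertices.
\item In Section 6 we match collapsing with creases and prove Theorem \ref{T2}. Section 7 shows that bubbles do occur with $A$ constant.
\end{enumerate}

Throughout, $u$ is a solution with data in a fixed bounded family. We write $X\lesssim Y$ for $X\le CY$ with $C$ depending only on the family, and $X\approx Y$ for inequalities in both directions.

\section{Conformal coordinates}

\subsection{The equations}

The cofactor matrix of $(u_{ij})$ is divergence free. Hence (\ref{abreu}) reads $\sum u^{ij}(r^2)_{ij}=-Ar^2$, and the Laplacian of $g$ is
$$ \Delta_gf=\sum u^{ij}f_{ij}+\langle d\log r,df\rangle_g . $$

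Near an edge $g$ is smooth and even in the coordinate $2\sqrt{\ell_E}$. So $(\oP,g)$ is a disc with geodesic sides meeting at right angles. We identify it conformally with the closed upper half-plane, including $\infty$. Write $z=t+iy$ and $g=\kappa|dz|^2$. The symbols $\nabla,\Delta,D$ refer to the flat coordinate $z$. We have
\begin{equation}\label{sys} \Delta r=-\tfrac12A\kappa r,\qquad \cD x_i=0,\qquad |\det Dx|=\kappa r, \end{equation}
where $\cD=\Delta-\nabla\log r\cdot\nabla$. Also
\begin{equation}\label{metric} G=\kappa|dz|^2+\kappa^{-1}\sum(\nabla x_i\cdot\nabla x_j)\,d\theta_id\theta_j . \end{equation}
An affine function $\ell$ on $P$ will also be regarded as a function of $z$, and then $\cD\ell=0$.

By reflection, $x$ and $\kappa$ extend across the interior of each edge as smooth even functions of $y$, and $r$ as a smooth odd function. The Guillemin conditions give
\begin{equation}\label{bc} d\sigma=2r_y\,dt,\qquad \ell_E=\tfrac14\kappa y^2+O(y^4). \end{equation}
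Indeed, take $x_1=\ell_E$ and $d\sigma=dx_2$. To leading order the distance to the edge is $2\sqrt{x_1}$ and $r^2=x_1/u_{22}$, while arc length on the edge is $\sqrt{u_{22}}\,dx_2$. At a vertex $p$ the function $\sqrt{z-p}$ is a smooth coordinate, so $r$ is $C^1$ and $\kappa r$ is bounded there.

\subsection{The interior estimate}

\begin{prop}\label{int}
The function $N=|\nabla\log r|+\sqrt\kappa+|(Dx)^{-1}D^2x|$ satisfies $N\lesssim y^{-1}$.
\end{prop}

We use a rescaling argument in the manner of Zalcman's lemma. Suppose $y_jN(z_j)\to\infty$ for a sequence of solutions. On the disc of radius $y_j/2$ about $z_j$, maximise the product of $N$ with the distance to the boundary circle, and rescale $z$ about the maximum point. This gives solutions of (\ref{sys}) on discs exhausting $\bC$, with $N(0)=1$ and $N\le2$.

Put $\tilde r=r/r(0)$ and $\tx=Dx(0)^{-1}(x-x(0))$. Then $\log\tilde r$, $D\tx$ and $(D\tx)^{-1}$ are locally bounded. The equations bound $\tilde r$ in $W^{2,p}_{\rm loc}$ and $\tx$ in $W^{3,p}_{\rm loc}$ for all $p$, and $\kappa=\kappa(0)\det D\tx/\tilde r$. So a subsequence converges, and $N(0)=1$ in the limit.

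The limit $\tilde r$ is positive on $\bC$, with $\Delta\tilde r\le-\kappa\tilde r/2K$. Hence $\tilde r$ is constant and $\kappa=0$. The limit $\tx$ is then a harmonic local diffeomorphism, and it is injective because the approximating maps are. Write $\tx=f+\bar h$ with $f,h$ entire. Since $|h'|<|f'|$ and $h'(0)=0$, Liouville's theorem gives $h'=0$. So $f$ is injective, hence linear, and $N(0)=0$. This is a contradiction. \done

Put $q=y^2\kappa$, the ratio of $g$ to the hyperbolic metric. For affine $\ell$ put
$$ \|\ell\|_z=y\,|\nabla\ell|(z). $$
This is the support function of the ellipse $\cE_z$, the image of the unit disc under $y\,Dx(z)$. By (\ref{sys}),
\begin{equation}\label{area} \Area(\cE_z)=\pi qr . \end{equation}

The following consequences of Proposition \ref{int} will be used without further comment. We have $q\lesssim1$. Over a hyperbolic ball of bounded radius, $r$, $q$ and $\|\ell\|_z$ vary by bounded factors. The operator $\cD$ satisfies uniform Harnack and gradient estimates on such balls; in particular ${\rm diam}\,\cE_z\lesssim1$. Finally, rescale such a ball to unit size and normalise $r,x$ as in the proof. Then (\ref{sys}) bounds all their derivatives, and (\ref{metric}), after a linear change of the $\theta_i$, gives
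\begin{equation}\label{intcurv} |\Rm|\lesssim q^{-1}. \end{equation}

\section{The boundary estimate}

\subsection{Preliminaries}

Let $I\subset\bR$ be the closed interval with centre $p$ and radius $\rho$. We write $kI$ for the concentric interval of radius $k\rho$, $D_I$ for the upper half-disc with diameter $I$, and $z_I=p+i\rho$. A subscript $I$ on $r,q,\cE$ or $\|\ell\|$ means evaluation at $z_I$. The intervals in this section may contain vertices.

\begin{lem}\label{super}
On $D_{10I}$ we have $y/\rho\lesssim r/r_I\lesssim\rho/y$, and the mean value of $r$ is $\lesssim r_I$. Also $\sigma(I)\gtrsim r_I$.
\end{lem}

Take $I=[-1,1]$. By the minimum principle, outside the unit hyperbolic ball about a point $z'$ the superharmonic function $r$ is at least a fixed multiple of $r(z')$ times the Green's function with pole $z'$. Applying this with $z'=i$, and then with the two points exchanged, gives the first assertion. For $y\le1/2$ the value $r(i)$ is at least the Poisson integral of $r(\cdot+iy)$, which gives the second. The third follows from the lower bound on $r$ and (\ref{bc}). \done

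The next lemma is an estimate of Carleson type (compare \cite{CFMS}).

\begin{lem}\label{decay}
Let $f$ be continuous on the closure of $D_{2I}$, with $\cD f=0$ and $f\le M(y/\rho)^{-m}$ inside, and with $f\le0$ on $2I$. Then on $D_{3I/2}$
$$ f\lesssim M\,\frac y\rho\sqrt{\frac r{r_I}}\lesssim M\sqrt{\frac y\rho}, $$
where the constants also depend on $m$.
\end{lem}

The point is the identity
$$ \Delta\big(r^{-1/2}f\big)=\big(\tfrac34|\nabla\log r|^2+\tfrac14A\kappa\big)\,r^{-1/2}f . $$
Take $I=[-1,1]$. For $\epsilon>0$ the function $\phi=(f-\epsilon)^+\sqrt{r_I/r}$ vanishes near the diameter, so its extension by zero is subharmonic on $\{|z|<2\}$. By Lemma \ref{super}, $\phi\lesssim M|y|^{-m-1/2}$. So its $L^p$ norm is $\lesssim M$ for some small $p>0$. The local maximum principle \cite[Theorem 9.20]{GT}, which bounds a subsolution by its $L^p$ norm for any $p>0$, gives $\phi\lesssim M$ for $|z|\le7/4$. Comparison with the harmonic measure of the semicircle gives $\phi\lesssim My$ for $|z|\le3/2$. Now let $\epsilon\to0$. The second inequality follows from Lemma \ref{super}. \done

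\begin{lem}\label{hull}
Let $\ell$ be affine. On $D_{3I/2}$,
\begin{equation}\label{hulleq} \ell\le\max_{2I}\ell+C\,\frac y\rho\sqrt{\frac r{r_I}}\ \|\ell\|_I . \end{equation}
If $\ell\ge0$ on $P$ then $\ell(z_I)\gtrsim\min_I\ell$.
\end{lem}

Put $f=\ell-\max_{2I}\ell$. The quantity $\|\ell\|_z$ grows at most exponentially with hyperbolic distance. So Lemma \ref{decay} applies, with a fixed $m$ and $M\approx f(z_I)^++\|\ell\|_I$. At a point below $z_I$, at a large fixed hyperbolic distance, we get $f\le\frac12(f(z_I)^++\|\ell\|_I)$. The value there differs from $f(z_I)$ by $O(\|\ell\|_I)$. Hence $f(z_I)^+\lesssim\|\ell\|_I$, which proves (\ref{hulleq}). For the last assertion, apply Lemma \ref{decay} to $\min_I\ell-\ell$ on the interval $I/2$, and use the Harnack inequality. \done

\subsection{The flux of $r$}

Fix a small $\epsilon_0>0$. Call an interval {\it thin} if $\ell_E\le\epsilon_0$ on it for some edge $E$.

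\begin{prop}\label{flux}
If $\epsilon_0$ is small enough, then $\sigma(I)\approx r_I$ whenever $2I$ is thin.
\end{prop}

The idea is that the flux of $r$ could only be too large if $-\Delta r$ had a large mass close to the boundary. By (\ref{sys}) this mass is an area in $P$, and Lemma \ref{hull} makes that area small compared with the flux.

Suppose $2J$ is thin, and normalise $J=[-1,1]$. For $h<1/2$ choose a cut-off function $\chi$, equal to $1$ on $J$ and supported in $\{|t|\le5/4,\ y\le h\}$. Green's formula gives
$$ \tfrac12\int\chi\,d\sigma=\int r\,\Delta\chi\ dt\,dy+\tfrac12\int_PA\chi\,dx . $$
By Lemma \ref{super} the first term on the right is at most $C_hr_J$.

Let $T$ be the convex hull of $x(2J)$. By (\ref{hulleq}) and Lemma \ref{super}, $x$ maps the support of $\chi$ into the Minkowski sum $T+C\sqrt h\,\cE_J$. The set $T$ has perimeter $\lesssim\sigma(2J)$ and area $\lesssim\epsilon_0\sigma(2J)$. The ellipse $\cE_J$ has diameter $\lesssim1$ and area $\lesssim r_J$. Hence
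$$ \sigma(J)\le C(\epsilon_0+\sqrt h)\,\sigma(2J)+C_h\,r_J . $$
We fix $\epsilon_0$ and $h$ so that the first coefficient is at most $1/16$.

It remains to absorb that term, which we do by a standard covering argument. Normalise $I=[-1,1]$, and let $S$ be the supremum of $\rho\,\sigma(J)$ over intervals $J$, of radius $\rho$, with $4J\subset2I$. It is finite. Divide such a $J$ into four equal intervals $J'$. Each $2J'$ is again an interval of this kind, and $r_{J'}\lesssim r_I/\rho$ by Lemma \ref{super}. So
$$ \sigma(J)\le4\cdot\frac1{16}\cdot\frac{2S}\rho+\frac{Cr_I}\rho . $$
Thus $S\le S/2+Cr_I$, and so $\sigma(I)\lesssim r_I$. The reverse inequality is in Lemma \ref{super}. \done

Call $I$ {\it good} if $100I$ is thin. For the rest of this section $I=[-1,1]$ is good and $c=r_I$. Note that $c\lesssim\sigma(\partial P)\lesssim1$. For affine $\ell$ let $[\ell]$ be the supremum of $|d\ell/d\sigma|$ on $100I$. It is at most a fixed multiple of the Euclidean norm of $d\ell$.

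\begin{lem}\label{holder}
There is a fixed $\gamma\in(0,1/2)$ such that $r\lesssim cy^\gamma$ and $q\lesssim y^\gamma$ on $D_{8I}$.
\end{lem}

Let $J$ have its centre in $8I$ and radius at most $1$. By Lemma \ref{super} and Proposition \ref{flux}, $\sigma(2J\setminus J)\gtrsim r_J\gtrsim\sigma(J)$. So $\sigma(J)\approx r_J$ decays like a power of the radius. This proves the first assertion.

Now let $J_k$ be concentric intervals of radius $\tau^k$, for a small $\tau$, and put $r_k=r_{J_k}$ and $e_k=\|\ell\|_{J_k}/\sqrt{r_k}$. Apply (\ref{hulleq}) on $J_k$ to $\pm\ell$, and then the gradient estimate at $z_{J_{k+1}}$. The oscillation of $\ell$ on $2J_k$ is $\lesssim[\ell]r_k$, so
$$ e_{k+1}\le C\tau\,e_k+C_\tau[\ell]\sqrt{r_k}. $$
Fix $\tau$ with $C\tau\le\sqrt\tau$. Iterating, and using the first assertion, we get
$$ \frac{\|\ell\|_z}{\sqrt{r(z)}}\lesssim y^{\gamma/2}\,\frac{\|\ell\|_I+c[\ell]}{\sqrt c}. $$
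If $B$ is the unit disc, this gives $r^{-1/2}\cE_z\subset Cy^{\gamma/2}c^{-1/2}(\cE_I+cB)$. The area of $\cE_I+cB$ is $\lesssim c$, so (\ref{area}) gives $q\lesssim y^\gamma$. \done

\subsection{The sharp estimates}

\begin{prop}\label{sharp}
Let $I=[-1,1]$ be good, $c=r_I$ and $p\in4I$. Write $R=|z-p|$. The following hold on $D_{4I}$.
\begin{enumerate}
\item[(a)] $r\approx cy$, and $r/c$ is bounded in $C^{1,\gamma}$.
\item[(b)] $|\ell(z)-\ell(p)|\lesssim c[\ell]R+\|\ell\|_IR^2$ and $|\nabla\ell|\lesssim c[\ell]+\|\ell\|_I\,y$, for every affine $\ell$.
\item[(c)] $q\lesssim cy+y^2$.
\item[(d)] $\ell(z)\gtrsim\ell(z_I)\,y^2$ if $\ell\ge0$ on $P$.
\end{enumerate}
\end{prop}

Put $\hat r=r/c$, so that $|\Delta\hat r|\lesssim y^{\gamma-2}\hat r$. We may take $\gamma$ irrational. Suppose $\hat r\lesssim y^\beta$ on a half-disc, where $\beta<1$ is a multiple of $\gamma$. The barrier $y^{\beta+\gamma}$, or $y-y^{\beta+\gamma}$ when $\beta+\gamma>1$, gives $\hat r\lesssim y^{\min(1,\beta+\gamma)}$ on a slightly smaller half-disc. After finitely many steps we have $\hat r\lesssim y$ on $D_{7I}$. Then $|\Delta\hat r|\lesssim y^{\gamma-1}$, and odd reflection and the usual potential estimate bound $\hat r$ in $C^{1,\gamma}(D_{6I})$. With Lemma \ref{super} this proves (a). It also shows that
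$$ \cD=\cD_0+O(y^{\gamma-1})\cdot\nabla,\qquad\text{where }\ \cD_0=\Delta-y^{-1}\partial_y . $$

For the other items we construct barriers from the formulae
$$ \cD_0R^\beta=\beta(\beta-1)R^{\beta-2},\qquad \cD_0y^\beta=\beta(\beta-2)y^{\beta-2}, $$
$$ \cD_0(R^\beta y)=\beta(\beta+1)R^{\beta-2}y-R^\beta/y . $$
These give $\cD_0R=0$ and $\cD_0(R^\gamma y)\le-R^\gamma/4y$. They also give $\cD_0\Psi\le-R^{1+\gamma}/y$, where
$$ \Psi=R^{2+\gamma}+5R^{1+\gamma}y-10\gamma^{-1}y^{2+\gamma}. $$
Moreover $\cD(\hat r^2)=-A\kappa\hat r^2$ lies between $-Cy^\gamma$ and $0$. Fix $M$ large and then $R_0$ small. In the half-disc $\{R\le R_0\}$ the functions
$$ \Phi_1=R+MR^\gamma y,\qquad \Phi_2=\Psi+M\hat r^2 $$
are supersolutions for $\cD$, and $\Phi_3=\hat r^2-M\Psi$ is a subsolution. We have $\Phi_1\approx R$ and $R^{2+\gamma}\le\Phi_2\lesssim R^2$.

On the diameter $|\ell-\ell(p)|\lesssim c[\ell]R$, by (a) and (\ref{bc}). On $D_{6I}$ we have $|\ell-\ell(p)|\lesssim c[\ell]+\|\ell\|_I$, by Lemma \ref{hull}. Comparison with a multiple of $c[\ell]\Phi_1+\|\ell\|_I\Phi_2$ gives the first part of (b). The second part follows from the gradient estimate, taking $p={\rm Re}\,z$.

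By (b), $\cE_z\subset C(cyB+y^2\cE_I)$. This set has area $\lesssim c^2y^2+cy^3$, so (\ref{area}) gives (c).

Finally, $\Phi_3\le0$ on the diameter, and also on the part of the arc $\{R=R_0\}$ where $y$ is less than a fixed constant. On the rest of the arc $\ell\gtrsim\ell(z_I)$, by the Harnack inequality. So $\ell\gtrsim\ell(z_I)\Phi_3$. On the vertical line through $p$ we have $\Psi\le0$, so $\Phi_3\ge\hat r^2$ there. This proves (d). \done

\section{Edges}

\subsection{Regularity along an edge}

The next result isolates the one inequality, $q\lesssim\ell_E$, needed for a curvature bound at an edge.

\begin{lem}\label{edge}
Suppose $J=[-1,1]$ and $100J$ lies in an edge $E$. Put $m=\ell_E(z_J)$, and suppose $q_J\lesssim m$. Then $\kappa\approx m$ and $|\Rm|\lesssim m^{-1}$ on $D_J$.

More precisely, there are affine coordinates $\tx_1=\ell_E/m$ and $\tx_2$, in which $\cE_J$ is comparable to the unit disc, with the following properties. The functions $\tx_i$, $r/r_J$ and $\kappa/m$ are bounded in $C^\infty(D_J)$, and
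\begin{equation}\label{edgemetric} g/m\approx d\tx_1^2/\tx_1+d\tx_2^2 . \end{equation}
Up to additive constants, the derivatives of $u/m$ with respect to $\tx_1,\tx_2$ are $\log\tx_1+O(1)$ and $O(1)$.
\end{lem}

Put $x_1=\ell_E$. The gradient estimate and (\ref{hulleq}) give $\|x_1\|_J\approx m$. Choose an affine function $x_2$, vanishing at $z_J$, such that $dx_1dx_2$ is the area form and $\nabla x_2\perp\nabla x_1$ at $z_J$. Then $[x_1]=0$, $[x_2]=1$ and $\|x_2\|_J=q_Jr_J/\|x_1\|_J\lesssim r_J$. Put $\tx_2=x_2/r_J$. The original coordinates are affine functions of $\tx$ with bounded coefficients, since ${\rm diam}\,\cE_J\lesssim1$.

Replace $u,x,r,\kappa,A$ by $u/m,\ \tx,\ r/r_J,\ \kappa/m,\ mA$. This preserves (\ref{sys}) and (\ref{bc}). By Proposition \ref{sharp}, $|\nabla x|\lesssim1$ on $D_{4J}$, and $\varrho=r/y$ is $\approx1$ and bounded in $C^\gamma$.

Let $\xi_i=\partial u/\partial x_i$. Up to sign, $r\nabla\xi_1$ and $r\nabla\xi_2$ are the rotations of $\nabla x_2$ and $\nabla x_1$ through a right angle. In particular ${\rm div}(r\nabla\xi_i)=0$. Put $\psi=\xi_1-2\log r$. The functions $\varrho,\psi,\xi_2$ are smooth and even in $y$, so we may regard them as axially symmetric functions on a ball in $\bR^3$. There they satisfy
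$$ \Delta\varrho=-\tfrac12A\kappa\varrho,\qquad {\rm div}(\varrho\nabla\psi)=A\kappa\varrho,\qquad{\rm div}(\varrho\nabla\xi_2)=0, $$
while
$$ \pm\kappa=(2\varrho+2y\varrho_y+\varrho\,y\psi_y)\,\partial_t\xi_2-(2\varrho_t+\varrho\psi_t)\,y\partial_y\xi_2 . $$
Note that $y\partial_y$ is a smooth vector field on $\bR^3$.

Since $|\nabla\psi|,|\nabla\xi_2|\lesssim1/y$, these two functions are bounded in $L^2$ after subtracting constants. The Schauder estimate for the third equation bounds $\xi_2$ in $C^{1,\gamma}$. So $\kappa\le|\nabla x_2||\nabla\xi_2|$ is bounded. The first two equations then bound $\varrho$ and $\psi$ in $C^{1,\gamma}$, so $\kappa$ and $A$ are bounded in $C^\gamma$. Continuing in this way we bound all derivatives of $\varrho,\psi,\xi_2,\kappa$ and $x$ on $D_J$.

By (\ref{bc}) and Proposition \ref{sharp}(d), $\kappa\gtrsim1$ on the edge. The derivative bounds and Proposition \ref{int} extend this to $D_J$. Now $x_1\approx y^2$, $|\nabla x_1|\lesssim y$ and $|\det Dx|\approx y$. This gives (\ref{edgemetric}) and the statement about $\cE_J$. Finally, the coefficients of (\ref{metric}) are uniformly smooth functions of $(t,y^2)$, with
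$$ u^{11}=\tfrac14\kappa y^2+O(y^4),\qquad u^{12}=O(y^2),\qquad\det(u^{ij})\approx y^2 . $$
So the rescaled metric is uniformly smooth and positive in the coordinates $(ye^{i\theta_1/2},t,\theta_2)$, and its curvature is bounded. \done

\subsection{Standard charts}

Let $\delta(z)$ be the Euclidean distance from $x(z)$ to $\partial P$. A {\it standard chart} is a choice of half-plane coordinate in which $I=[-1,1]$ is good and $\delta(z_I)\gtrsim1$, with the constant supplied by the next lemma. Its {\it centre} is $z=0$ and its {\it thickness} is $c=r_I$.

\begin{lem}\label{cover}
Every point of $\partial P$ is the centre of a standard chart. For every point of $P$ there is a standard chart in which the point either lies in $D_I$ or is at bounded hyperbolic distance from $z_I$.
\end{lem}

Let $o$ be the centre of a disc of radius $K^{-1}$ in $P$. Divide $\partial P$ into a bounded number of segments $\Gamma$ of length at most $\epsilon_0$. Given $\Gamma$, draw the line from one of its points through $o$, and put $\infty$ at the other point where this line meets $\partial P$. We may assume $\epsilon_0$ is so small that any $\ell_E$ which is at most $\epsilon_0$ somewhere on $\Gamma$ exceeds $\epsilon_0$ at $\infty$. Then for $p\in\Gamma$ there is a largest good interval $I$ centred at $p$.

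We claim that $\ell_E(z_I)\gtrsim1$ for every edge $E$. If $\ell_E(p)>\epsilon_0$ this follows from Proposition \ref{sharp}(b) and the Harnack inequality. Otherwise, by maximality, the boundary arc $\{\ell_E>\epsilon_0\}$ meets $101I$. It contains $\infty$ but not $p$, so it contains a half-line starting in $101I$. The claim now follows from the last part of Lemma \ref{hull} and the Harnack inequality. Thus $I$, suitably normalised, gives a standard chart.

Given an interior point $z$, some $\Gamma$ has harmonic measure $\gtrsim1$ as seen from $z$. In the coordinate attached to it, $\Gamma$ contains an interval of length $\gtrsim y$ at distance $\lesssim y$ from $z$. Let $p$ be its midpoint. The interval is thin, so the largest good interval at $p$ has radius $\gtrsim y$. This gives the second assertion. \done

\subsection{Proof of Theorem \ref{T1}}

\begin{prop}\label{chart}
In a standard chart of thickness $c$, let $\rho(z)$ be the smaller of $1$ and the flat distance from $z$ to the nearest vertex. Then on $D_{2I}$
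$$ \kappa\approx1+c/\rho,\qquad|\Rm|\lesssim(c\rho+\rho^2)^{-1}. $$
\end{prop}

Fix $z$. The number of vertices is bounded, so there is an interval $J\subset4I$ of radius $\approx\rho$, with $100J$ in an edge $E$, such that $z$ lies in $D_J$ or at bounded hyperbolic distance from $z_J$. We claim that
\begin{equation}\label{mest} m=\ell_E(z_J)\approx c\rho+\rho^2 . \end{equation}
The upper bound is Proposition \ref{sharp}(b), and $m\gtrsim\rho^2$ by Proposition \ref{sharp}(d). It remains to see that $m\gtrsim c\rho$ when $\rho$ is small.

In this case $E$ ends within distance $O(\rho)$ of $J$. For a definite arc length beyond that end, $\partial P$ makes an angle with $E$ which is bounded away from $0$ and $\pi$. (This follows from the bounds on the exterior angles, the inradius and the diameter.) So $\ell_E$ grows there at a definite rate with respect to $\sigma$. Since $d\sigma\approx c\,dt$, we have $\ell_E\gtrsim c\rho$ on an interval of radius $\rho$ at distance $O(\rho)$ from $J$. Lemma \ref{hull} and the Harnack inequality give (\ref{mest}).

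Now Proposition \ref{sharp}(c) says exactly that $q_J\lesssim m$. The Proposition follows from Lemma \ref{edge} and (\ref{intcurv}). \done

If $z\in D_I$ and $\rho$ is small, integrating $\sqrt\kappa$ along the segment to the nearest vertex gives $d^2\lesssim c\rho+\rho^2$. So $|\Rm|\lesssim1+d^{-2}$ on $D_I$. At bounded hyperbolic distance from $z_I$ we have $q\approx1$, so $|\Rm|\lesssim1$ by (\ref{intcurv}). By Lemma \ref{cover} this proves Theorem \ref{T1}.

We record two further consequences. In a standard chart $|\nabla x|\lesssim1\lesssim\kappa$ and $\delta\lesssim y$. Hence
\begin{equation}\label{core} |u^{ij}|\lesssim1\ \text{ on }P,\qquad q\approx1\ \text{ where }\delta\gtrsim1 . \end{equation}

\section{The vertices}

From now on the edge lengths are bounded below. Take a standard chart centred at a vertex. Since $d\sigma\lesssim dt$, there is a fixed half-disc $U$ about $0$ which is a definite distance from the other vertices. Use the defining functions of the two edges as coordinates $x_1,x_2$. This multiplies $dx$, $\sigma$ and $r$ by a constant $\approx1$. In this section we take $c=r_y(0)$, which is comparable to the thickness.

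For $0<s\le c$ put
$$ x'(z)=\frac{x(sz)}{cs},\qquad r'(z)=\frac{r(sz)}{cs}. $$
These functions describe the metric $G/cs$.

\begin{lem}\label{blow}
Take a sequence of solutions and scales with $s\to0$ and $s/c\to k$. A subsequence of the rescaled metrics converges smoothly away from the vertex to $T(a_1,a_2)$, where $a_1\approx a_2\approx k$.
\end{lem}

By Proposition \ref{sharp} we have $r'\to y$ in $C^1_{\rm loc}$, and
$$ |\nabla x'|\lesssim1+(s/c)y,\qquad x_i'\gtrsim(s/c)y^2 . $$
So a subsequence of the $x'$ converges locally uniformly on the closed half-plane. By Lemma \ref{edge} and Proposition \ref{chart} the maps and the metrics converge smoothly away from $0$.

The limit satisfies $\cD_0x_i'=0$. By (\ref{bc}), after reflecting $t$ if necessary, its boundary values are those of
$$ \eta_1=|z|+t,\qquad\eta_2=|z|-t . $$
These also satisfy $\cD_0\eta_i=0$. It follows that $h_i=(x_i'-\eta_i)/y^2$ satisfies $\Delta h_i+3y^{-1}\partial_yh_i=0$. So $h_i$ is an axially symmetric harmonic function on the complement of a line in $\bR^5$, with $|h_i|\lesssim k+1/y$. The line has codimension four, so this singularity is removable. By the mean value property $h_i$ is bounded, and hence it is a constant $a_i$. Letting $y\to\infty$ in our bounds gives $a_i\approx k$.

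Since $\eta_1\eta_2=y^2$, we have found the map in (\ref{TN}). The formula $\kappa=|\det Dx'|/y$ gives the metric in (\ref{TN}). \done

To pass across the vertex we use a standard regularity principle. Suppose that $|\Rm|$ is bounded on a ball about a vertex and $A$ is bounded in $C^\infty$. Then all covariant derivatives of the curvature are bounded on smaller balls. Indeed, lift by the exponential map and use harmonic coordinates, in which the metric is bounded in $W^{2,p}$. The Ricci form is closed and its divergence is determined by $d(A\circ x)$, while the $x_i$ are potentials of Killing fields with fixed weights at the vertex. The elliptic estimates can therefore be iterated.

\begin{prop}\label{vertex}
We have $|\Rm|\lesssim c^{-2}$ on $U$. If $c\to0$ along a sequence, then a subsequence of the metrics $c^{-2}G$, based at the vertex, converges smoothly to some $T(a_1,a_2)$ with $a_1,a_2>0$. If in addition $\lambda_\alpha\to\lambda$ are linear functions with $\|\lambda_\alpha\|_I\lesssim c$, then $\lambda(a_1,a_2)=0$.
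\end{prop}

Suppose that the maximum $M$ of $|\Rm|$ on $U$ satisfies $Mc^2\to\infty$ along a sequence. Take $s=1/(Mc)$, so that $s/c\to0$. The rescaled metrics have curvature at most $1$. By Proposition \ref{chart} this value is attained at bounded distance from the vertex. By Lemma \ref{blow} they converge to the flat metric away from the vertex. This contradicts the bound on the derivative of the curvature, and so proves the first assertion.

Now take $s=c\to0$. The rescaled metrics have bounded curvature, and they converge away from the vertex to $T(a_1,a_2)$ with $a_i\approx1$. In particular the volume of the unit ball is bounded below. By the regularity principle and the Cheeger--Gromov compactness theorem, the convergence is smooth across the vertex. Finally, Proposition \ref{sharp}(b) gives $|\lambda_\alpha(x')|\lesssim|z|$. So the coefficient of $y^2$ in $\lambda(x')$ vanishes in the limit. \done

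\section{Creases}

\subsection{Small thickness produces a crease}

\begin{prop}\label{strip}
Let $z$ be a point with $\delta(z)\gtrsim1$, and suppose $c=r(z)$ is sufficiently small. Then there is an affine function $\lambda$ with unit gradient such that $|\lambda(z)|+\|\lambda\|_z\lesssim c$. For a fixed $\epsilon>0$, the strip $P\cap\{|\lambda|\le\epsilon c\}$ lies within bounded $g$-distance of $z$, and on it
$$ |d\lambda|_g\lesssim c,\qquad|u-\ell|+|d(u-\ell)|_g\lesssim1, $$
where $\ell$ is the affine function tangent to $u$ at $x(z)$. In particular $L(\lambda^+)\lesssim c^2$.
\end{prop}

Some edge $E_1$ has harmonic measure $\gtrsim1$ as seen from $z$. So does the boundary arc on which $\ell_{E_1}\ge\frac12\ell_{E_1}(z)$. For otherwise we could put $z=i$ and put $\infty$ in that arc, and Lemma \ref{decay} on a very long interval would give a contradiction. Hence there are intervals $J_1,J_2$ such that each $100J_i$ lies in an edge, each $z_{J_i}$ is at bounded hyperbolic distance from $z$, and the images $e_1,e_2\in\partial P$ of their centres satisfy $|e_1-e_2|\gtrsim1$.

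By the Harnack inequality, Lemma \ref{edge} applies to both intervals with $m\approx1$. Thus $\cE_z$ has major axis $\approx1$, and by (\ref{area}) it has minor axis $\approx c$. Let $\lambda_0$ be the affine function with unit gradient along the minor axis which vanishes at $x(z)$. By Proposition \ref{sharp}(b), $\lambda_0(e_i)=O(c)$. So there is a $\lambda$ with unit gradient, vanishing at $e_1$ and $e_2$, with $\lambda-\lambda_0=O(c)$ on $P$. This gives the first assertion. The line $\{\lambda=0\}$ passes close to $x(z)$, so it meets $\partial P$ at a definite angle.

Let $X_1=\lambda/c$ and let $X_2$ be Euclidean length along this line. In the affine coordinates $X$ the ellipse $\cE_z$ is comparable to the unit disc. So $X$ is related to each set of coordinates $\tx$ of Lemma \ref{edge} by an affine map whose linear part and its inverse are bounded. The required estimates therefore hold on $D_{J_1}$ and $D_{J_2}$. They also hold within any bounded hyperbolic distance of $z$, where $g\approx|dX|^2$.

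It remains to see that these sets cover the strip. By (\ref{edgemetric}), $x(D_{J_i})$ contains a definite $X$-neighbourhood of $e_i$ in $\oP$. For small $\epsilon$ the wider strip $\{|X_1|\le2\epsilon\}$ lies in the convex hull of these two neighbourhoods, so $0\le u-\ell\lesssim1$ on it. Consider the part of $\{|X_1|\le\epsilon\}$ outside the two neighbourhoods. By convexity the $X$-gradient of $u-\ell$ is bounded there. By the Cauchy--Schwarz inequality, line segments in this part have bounded $g$-length. Since $\delta\gtrsim1$ there, (\ref{core}) shows that their hyperbolic length is bounded too, as required. The last assertion follows from (\ref{line}). \done

This gives the inequality in Corollary \ref{C2}. We have $\mu\le1$, and Proposition \ref{strip} shows that every standard chart has $c^2\gtrsim\mu$. Now apply Proposition \ref{vertex} near the vertices and Theorem \ref{T1} elsewhere.

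\subsection{The set of creases}

We turn to the sequence in Theorem \ref{T2}. If $\lambda$ has unit gradient and $\max_P\lambda=h>0$, then
\begin{equation}\label{cap} \int_P\lambda^+dx\lesssim h\int_{\partial P}\lambda^+d\sigma, \end{equation}
because each chord is shorter than the boundary arc it cuts off. So $L(\lambda^+)>0$ for small $h$. Since $L(\lambda^+)=L((-\lambda)^+)$, the creases form a compact family and $Z$ is closed.

Suppose two creases $\{\lambda_1=0\}$ and $\{\lambda_2=0\}$ meet at $e\in\oP$. Choose signs so that near $e$ the closure of the sector $W=\{\lambda_1,\lambda_2>0\}$ lies in $P\cup\{e\}$. By (\ref{core}) a subsequence of the $(u_\alpha^{ij})$ has a weak limit $H\ge0$ in $L^\infty$, and (\ref{parts}) holds with $H$ in place of $(u^{ij})$. The function $\tau\mapsto L((\lambda_i-\tau)^+)$ is non-negative, is $C^{1,1}$ near $0$ and vanishes at $0$. So it is $O(\tau^2)$, and
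$$ \int_{|\lambda_i|<h}H(d\lambda_i,d\lambda_i)\,dx=O(h^3). $$
Let $\chi$ be a smoothed step function and $f$ a smooth convex function. Apply (\ref{parts}) to $f\chi(\lambda_1/h)\chi(\lambda_2/h)$. By the Cauchy--Schwarz inequality, the terms containing derivatives of $\chi$ are $O(h)$. Hence $L(f1_W)\ge0$. But we can take $f\ge0$ to be a function of $\lambda_1+\lambda_2$ which is positive at $e$ and vanishes on $W$ outside a small neighbourhood of $e$. Then $L(f1_W)=-\int_WAf<0$, a contradiction.

So the creases are disjoint. Among the regions cut off by creases there is one of least area, and its interior misses $Z$. Thus $Z\ne\oP$. Each crease cuts off a vertex on either side, so a component $Q$ of $\oP\setminus Z$ is bounded by finitely many creases.

\subsection{Convergence and collapse}

To each point $x\in\oP_\alpha$ attach a standard chart as in Lemma \ref{cover}, and let $c_\alpha(x)$ be its thickness. By Proposition \ref{chart}, for a small fixed $d_0$ the ball $B(x,d_0)$ lies in $D_{2I}$ or within bounded hyperbolic distance of $z_I$. Also $B(x,d_0/2)$ contains points with $y\gtrsim1$. So the maximum of $r$ on either ball is $\approx c_\alpha(x)$. It follows that $c_\alpha$ changes by a bounded factor over any bounded $g_\alpha$-distance. By (\ref{sys}) the Euclidean area of $B(x,d_0)$, which measures the volume lying over it, is $\lesssim c_\alpha(x)$.

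\begin{lem}\label{dich}
Let $x_\alpha\to x$. If $x\in Z$ then $c_\alpha(x_\alpha)\to0$. If $x\notin Z$ then $c_\alpha(x_\alpha)$ is bounded below, and a subsequence of the metrics converges smoothly over a neighbourhood of $x$.
\end{lem}

Suppose first that $c_\alpha(x_\alpha)\to0$ along a subsequence. Apply Proposition \ref{strip} at the points $z_I$. A subsequence of the resulting functions $\lambda_\alpha$ converges to a function defining a crease. By Proposition \ref{sharp}(b) and the interior estimate, $\lambda_\alpha(x_\alpha)\to0$. So $x\in Z$.

Suppose next that $c_\alpha(x_\alpha)$ is bounded below along a subsequence. In the proof of Proposition \ref{chart} we then have $m\approx r_J\approx\rho$, and $\cE_J$ is comparable to a disc of radius $\rho$. By (\ref{edgemetric}), $g_\alpha$ is bounded above on $B(x_\alpha,d_0)$ by a fixed multiple of $\sum d\ell_E^2/\ell_E$. So this ball contains all points of $\oP_\alpha$ in a fixed Euclidean neighbourhood of $x$, and (\ref{line}) shows that no crease passes through $x$. Smooth convergence of a subsequence follows from Proposition \ref{int} and Lemma \ref{edge} away from the vertices. At a vertex it follows from Proposition \ref{vertex}, the lower bound on the volume, and the regularity principle. \done

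The second item of Theorem \ref{T2} follows at once. We also obtain subsequential limits on each component $Q$. These are smooth toric K\"ahler metrics, so they satisfy the Guillemin conditions along $Q\cap\partial P$ (see \cite{Ab,D2}).

By Lemma \ref{dich} and the bounded variation of $\log c_\alpha$, the $g_\alpha$-balls of any fixed radius about a point of $Q$ stay a definite Euclidean distance from $Z$. So the limits are complete. The vertices in $Z$ move off to infinite distance, so Theorem \ref{T1} shows that the limits have bounded curvature.

\subsection{Uniqueness of the limit}

Let $u,u'$ be two limits on $Q$, possibly from different sequences with the same limit data. Write $g,g'$ for their Hessians and $H,H'$ for the inverses. We adapt the usual convexity argument \cite{D1}, using Proposition \ref{strip} to cut off the ends.

Suppose $f$ is smooth on $\oP$ and its Hessian has compact support in $Q$. Passing to the limit in (\ref{parts}) gives
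\begin{equation}\label{both} \int_Q\sum H^{ij}f_{ij}\,dx=L(f)=\int_Q\sum H'^{ij}f_{ij}\,dx . \end{equation}
This remains true if we add to $f$ the product of $u$ with a smooth function of compact support in $Q$. Indeed the extra boundary terms in the integration by parts are $O(\ell_E\log\ell_E)$.

For each crease bounding $Q$, take a point of $Q$ close to its midpoint. By Lemma \ref{dich} and a diagonal argument, the value $c$ of $r$ at this point, computed from $u$, tends to zero as the point approaches the crease. Proposition \ref{strip} passes to the limit. It gives a strip $\Sigma=\{|\lambda|\le\epsilon c\}$, compact in $Q$, and an affine function $\ell$. The strip does not meet the crease, so it converges to the crease as the point does.

Let $Q_0$ be the region between these strips. Define $f=u$ on $Q_0$, $f=\ell$ beyond each strip, and
$$ f=\ell+\chi(\lambda/\epsilon c)^2(u-\ell) $$
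on $\Sigma$, where $\chi$ is a fixed cut-off function. The bounds on $u-\ell$ give
$$ -Cc^{-2}d\lambda^2\le(f_{ij})\le2g+Cc^{-2}d\lambda^2\qquad\text{on }\Sigma . $$
Applying (\ref{both}) to functions of $\lambda$, we find
$$ \int_\Sigma H'(d\lambda,d\lambda)\,dx=\int_\Sigma H(d\lambda,d\lambda)\,dx\lesssim c^3 . $$
So (\ref{both}), applied to $f$, gives
$$ \int_{Q_0}{\rm tr}(H'g)\,dx\le2\,\Area(Q_0)+O(c), $$
with one error term for each strip. In the limit, $\int_Q{\rm tr}(H'g)\,dx\le2\,\Area(Q)$. The same holds with $u,u'$ exchanged. But ${\rm tr}(H'g)+{\rm tr}(Hg')\ge4$, with equality only where $g=g'$. Hence $g=g'$, and the whole sequence converges.

\subsection{Completion of the proof of Theorem \ref{T2}}

Suppose there is just one crease. Let $u_\alpha$ converge on $\{\lambda<0\}$ and $u_\alpha-\ell_\alpha$ on $\{\lambda>0\}$, with $\ell_\alpha$ affine. If a subsequence of the $\ell_\alpha$ were bounded, convexity would bound the gradient of $u_\alpha$ near the midpoint of the crease. A segment crossing the crease would then have bounded length, contrary to the second item. So $n_\alpha=|\ell_\alpha|/|\lambda|\to\infty$, for any norm on affine functions. Any subsequential limit of $u_\alpha/n_\alpha$ is convex, vanishes on $\{\lambda<0\}$, and is affine of norm $|\lambda|$ on $\{\lambda>0\}$. So it is $\lambda^+$. This finishes the first item.

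For the third item, take $d_0$ so small that $B(v_\alpha,d_0)$ lies in the half-disc $U$ of Section 5. If $v\notin Z$, then Lemma \ref{dich} and Proposition \ref{vertex} bound $M_\alpha$.

If $v\in Z$, then $c=c_\alpha(v_\alpha)\to0$. As in the proof of Lemma \ref{dich}, the lines $\{\lambda_\alpha=0\}$ converge to the unique crease through $v$. By Proposition \ref{vertex}, every subsequence has a further subsequence along which $c^{-2}G_\alpha\to T(a_1,a_2)$, with $(a_1,a_2)$ a positive multiple of $(1,b)$. This limit is not flat, so by Theorem \ref{T1} the maximum $M_\alpha$ is attained at bounded rescaled distance from $v_\alpha$. Thus $c^2M_\alpha$ converges to the maximum curvature of the limit. It follows that $M_\alpha G_\alpha$ converges to the multiple of $T(1,b)$ whose maximum curvature is $1$. This does not depend on the subsequence, and Theorem \ref{T2} is proved.

\section{An example}

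\subsection{An octagon with two Taub--NUT bubbles}

For small $\beta\ge0$ let $P_\beta$ be the convex hull of the points $(0,\pm(1+\beta))$, $(\pm1,\pm1)$ and $(\pm2,0)$. Take $A=1$, and
$$ d\sigma=\frac{13+7\beta}{12}\,|dx_1|\ \text{ for }|x_1|<1,\qquad d\sigma=\frac{5-\beta}{12}\,|dx_1|\ \text{ for }|x_1|>1 . $$
These values make $L(\ell\,1_{\{x_1>0\}})=0$ for all affine $\ell$. We claim that $L(\lambda^+)>0$ for every line crossing $P_\beta$ except $\{x_1=0\}$.

First let $\beta=0$. We move Lebesgue measure on $\{x_1>0\}$ to $\sigma$ by four steps, none of which decreases the integral of a convex function.
\begin{enumerate}
\item Push the mass of the rectangle $\{0<x_1<1\}$ vertically to the two horizontal edges.
\item Replace the unit mass of the triangle $\{x_1>1\}$ by mass $1/3$ spread uniformly on each of its sides. (This is the inequality (\ref{cone}) below.)
\item Spread the mass on the vertical side uniformly over the part where $1/2\le|x_2|\le1$.
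\item Split the mass at $(1,\pm(1-\tau/2))$ equally between $(1-\tau,\pm1)$ and $(1+\tau,\pm(1-\tau))$, for $0\le\tau\le1$.
\end{enumerate}
The resulting densities are $1+\frac1{12}$ and $\frac13+\frac1{12}$, as required. If $L(\lambda^+)=0$, then the first two steps force the line to be vertical with $|x_1|\le1$, and the last forces it to be $\{x_1=0\}$.

Now let $\beta>0$ be small. Consider $L((x_1-\ell(x_2))^+)$ as a function of the affine function $\ell$. It vanishes to first order at $\ell=0$, and its Hessian is continuous in $(\beta,\ell)$. At $(0,0)$ the Hessian is the positive definite form
$$ \tfrac{13}{12}\big(\ell(1)^2+\ell(-1)^2\big)-\int_{-1}^1\ell^2 . $$
This proves the claim for lines near $\{x_1=0\}$. Lines near the boundary are covered by (\ref{cap}), and the others by compactness.

For any polygon with centroid $0$ and outward normal $\nu$, let $\sigma_0$ be $\frac12x\cdot\nu$ times arc length. Its functional, with $A=1$, satisfies
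\begin{equation}\label{cone} L_0(f)=\tfrac12\int_P\sum x_i\partial_if\,dx\ge\tfrac12\int_P(f-f(0))\,dx\ge0 \end{equation}
for convex $f$, with equality only if $f$ is affine. On $P_\beta$ take
$$ \sigma_\alpha=(1-\alpha^{-1})\sigma+\alpha^{-1}\sigma_0 . $$
Then $L_\alpha(\lambda^+)>0$ for every line crossing $P_\beta$, so by the main theorem of \cite{D4} there is a solution $u_\alpha$ with $A=1$. By Theorem \ref{T2}, bubbles form at the two vertices $(0,\pm(1+\beta))$. By symmetry $b=1$, so both are the Ricci-flat Taub--NUT metric.

This also shows that Corollary \ref{C2} is sharp. Here $\mu_\alpha\approx\alpha^{-1}$. In the standard chart at one of these vertices we may put $\infty$ at the other one, and then the crease is the imaginary axis. Along a part of it of definite Euclidean length we have $|dx_1|_g\gtrsim c$. So (\ref{line}) gives $c^2\lesssim L_\alpha(x_1^+)\approx\alpha^{-1}$, and $M_\alpha\approx c^{-2}\gtrsim1/\mu_\alpha$.

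\subsection{Discussion}

Two matters are left open. First, the discussion in \cite{D4} allows any function $A$, whereas we assume $A>0$. This covers every constant scalar curvature metric and every extremal metric of positive scalar curvature. It is used essentially in Proposition \ref{int} and in Section 3. Second, we have not determined the precise asymptotics of the complete ends. The example in \cite{D4} has ends modelled on the product of a sphere and a hyperbolic cusp, but the metrics in \cite{AAS} indicate that one should not expect a product in general.

\begin{thebibliography}{99}

\bibitem{Ab} Abreu, M. {\em K\"ahler geometry of toric varieties and extremal metrics} Internat. J. Math. {\bf 9} 641--651 1998

\bibitem{AS} Abreu, M. and Sena-Dias, R. {\em Scalar-flat K\"ahler metrics on non-compact symplectic toric 4-manifolds} Ann. Global Anal. Geom. {\bf 41} 209--239 2012

\bibitem{An1} Anderson, M.T. {\em Orbifold compactness for spaces of Riemannian metrics and applications} Math. Ann. {\bf 331} 739--778 2005

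\bibitem{An2} Anderson, M.T. {\em Canonical metrics on 3-manifolds and 4-manifolds} Asian J. Math. {\bf 10} 127--163 2006

\bibitem{AAS} Apostolov, V., Auvray, H. and Sektnan, L.M. {\em Extremal K\"ahler Poincar\'e type metrics on toric varieties} arXiv:1711.08424

\bibitem{CFMS} Caffarelli, L., Fabes, E., Mortola, S. and Salsa, S. {\em Boundary behavior of nonnegative solutions of elliptic operators in divergence form} Indiana Univ. Math. J. {\bf 30} 621--640 1981

\bibitem{CT} Cheeger, J. and Tian, G. {\em Curvature and injectivity radius estimates for Einstein 4-manifolds} J. Amer. Math. Soc. {\bf 19} 487--525 2006

\bibitem{CLS} Chen, B., Li, A.-M. and Sheng, L. {\em Extremal metrics on toric surfaces} arXiv:1008.2607

\bibitem{CC} Chen, X. and Cheng, J. {\em On the constant scalar curvature K\"ahler metrics (II): existence results} J. Amer. Math. Soc. {\bf 34} 937--1009 2021

\bibitem{CW} Chen, X. and Weber, B. {\em Moduli spaces of critical Riemannian metrics with $L^{n/2}$ norm curvature bounds} Adv. Math. {\bf 226} 1307--1330 2011

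\bibitem{D1} Donaldson, S.K. {\em Scalar curvature and stability of toric varieties} J. Differential Geom. {\bf 62} 289--349 2002

\bibitem{D2} Donaldson, S.K. {\em Interior estimates for solutions of Abreu's equation} Collect. Math. {\bf 56} 103--142 2005

\bibitem{D4} Donaldson, S.K. {\em Constant scalar curvature metrics on toric surfaces} Geom. Funct. Anal. {\bf 19} 83--136 2009

\bibitem{GT} Gilbarg, D. and Trudinger, N.S. {\em Elliptic partial differential equations of second order} Second edition, Springer 1983

\bibitem{J} Joyce, D.D. {\em Explicit construction of self-dual 4-manifolds} Duke Math. J. {\bf 77} 519--552 1995

\bibitem{LLS} Li, A.-M., Lian, Z. and Sheng, L. {\em Extremal metrics on toric manifolds and homogeneous toric bundles} arXiv:2110.08491

\bibitem{Sz} Sz\'ekelyhidi, G. {\em Extremal metrics and K-stability} PhD thesis, arXiv:math/0611002

\bibitem{TV} Tian, G. and Viaclovsky, J. {\em Moduli spaces of critical Riemannian metrics in dimension four} Adv. Math. {\bf 196} 346--372 2005

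\bibitem{W} Weber, B. {\em A classification of scalar-flat toric K\"ahler instantons in dimension 4} arXiv:2104.00892

\bibitem{ZZ} Zhang, J. and Zhou, K. {\em On the geometry of non-collapsed polarized cscK surfaces} arXiv:2606.02816

\end{thebibliography}

\end{document}
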